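# Every closed set is the set of singular times of a mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed set $K\subset\mathbb R$ we construct a mean curvature flow of embedded hypersurfaces with smooth boundary in Euclidean $\mathbb R^8$ whose space-time singular set is exactly $\{0\}\times K$. The flow has multiplicity one and bounded mean curvature, and it is a limit of smooth flows. We also realize every compact $K\subset(0,1)$ as the set of singular times of a flow of closed hypersurfaces, for a fixed smooth metric on any manifold of dimension at least nine. In both settings the curvature can blow up faster than any prescribed rate.

## 1. Introduction

Can the singular times of a mean curvature flow with smooth data accumulate? Can they form a Cantor set? This is a parabolic counterpart of Almgren's question about fractal singular sets of minimal surfaces. Simon [Si] and Liu [Liu] constructed such minimal surfaces in specially chosen smooth metrics, and Simon pointed out that the Euclidean case is open.

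The best previous results for mean curvature flow are the following.

* **Finiteness.** Compact surfaces obtained by rotating a graph develop finitely many singularities [AAG]. So do generic closed surfaces in $\mathbb R^3$ and generic mean-convex hypersurfaces, by Daniels-Holgate, Hershkovits and Székelyhidi [DHS]. For closed Euclidean flows with only cylindrical singularities, Colding and Minicozzi [CM] proved rectifiability of the singular set and conjectured that it has finitely many components.
* **Examples.** Miura [Mi] obtained infinitely many singular times, but his initial surface is singular and the times accumulate at $0$. Tsiamis [Ts] prescribed any closed subset of a linear subspace as the singular set at a single time, for a noncompact flow in a non-Euclidean metric. In Euclidean space, Chen [Ch] prescribed finite singular sets, and Huang and Zhao [HZ] constructed local Tychonoff-type flows that become singular along a linear subspace.
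* **Bounded mean curvature.** Velázquez [V] constructed singularities modelled on the Simons cone. Stolarski [St1] proved that some have bounded mean curvature, and Angenent, Daskalopoulos and Sesum [ADS] continued them with this bound. These flows and their Lagrangian analogues [SS] have one singular time and a power blow-up rate. The local theory of flows with bounded mean curvature is developed in [St2].

I know of no earlier embedded, multiplicity-one flow with smooth initial and boundary data whose singular times accumulate in a compact region of space, in any metric. Nor do I know such a flow in the Euclidean metric whose singular set has fractional dimension.

### Results

Write $X=(x,\xi)\in\mathbb R^4\times\mathbb R^4$ and $r=|x|$. The Simons cone is $\mathbf C=\{|\xi|=|x|\}$.

**Theorem 1.** *There are constants $d_0,C>0$ with the following property. Let $d:\mathbb R\to[0,d_0]$ be 1-Lipschitz. Put $K=d^{-1}(0)$ and $\alpha=\exp(-d^{-5})$, with $\alpha=0$ on $K$. Then there is a Lipschitz function $u\ge0$ such that*
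$$M_t=\{(x,\xi):|x|\le\tfrac12,\ |\xi|=u(|x|,t)\},\qquad t\in\mathbb R,$$
*has these properties.*

1. *Away from $\{0\}\times K$, $M_t$ is a smooth embedded Euclidean mean curvature flow, up to its boundary.*
2. *For $t\in K$, $M_t=\mathbf C\cap\{|x|\le\frac12\}$, and the tangent flow at $(0,t)$ is $\mathbf C$ with multiplicity one.*
3. *For $t\notin K$,*
$$|u-r|\le\alpha^{1/4},\qquad |H|\le\alpha^{1/4},\qquad \Big|\log\max_{M_t}|A|-\tfrac13d^{-5}\Big|\le Cd^{-4}.$$
4. *The flow is a limit of smooth embedded flows. It satisfies Brakke's inequality with equality: for all $C^1$ functions $\Phi$ supported away from the boundary,*
$$\int_{M_{t_2}}\Phi-\int_{M_{t_1}}\Phi=\int_{t_1}^{t_2}\!\!\int_{M_t}\big(\Phi_t+\vec H\cdot\nabla\Phi-|\vec H|^2\Phi\big)\,dt.\tag{1}$$

Every closed $K$ occurs: take $d=\min\{d_0,\operatorname{dist}(\cdot,K)\}$. Thus the singular set can have any parabolic Hausdorff dimension in $[0,2]$. Taking $K=[0,\infty)$ gives a smooth flow that forms a singularity and keeps it forever. Products with $\mathbb R^k$ give examples in all higher dimensions.

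**Theorem 2.** *Let $K\subset(0,1)$ be compact. Every manifold of dimension at least $9$ carries a smooth time-independent metric and a family $(N_t)_{0\le t\le1}$ of compact embedded hypersurfaces without boundary such that:*

* *$N_t$ is singular exactly when $t\in K$, so in particular $N_0$ is smooth;*
* *$N_t$ is a smooth mean curvature flow away from the singular points;*
* *the mean curvature is bounded and (1) holds.*

**Corollary 3.** *Let $R:[-1,0)\to(0,\infty)$ be continuous. In either setting there is a flow that is smooth on some interval $[-\varepsilon,0)$, has bounded mean curvature, and satisfies $\max|A|(t)\ge R(t)$ there.*

The flows in both theorems are unit-regular Brakke flows. I do not prove that they are the only weak continuations past the first singular time. In Theorem 1 the boundary moves, and in Theorem 2 the metric is constructed. The case of closed Euclidean hypersurfaces, including the conjecture in [CM], is not settled here.

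### Method

Fila and Lankeit [FL] showed that a parabolic equation can fail to smooth a singularity. They linearize at a singular steady state, solve the linear equation by Bessel functions, and turn that solution into a barrier for the nonlinear equation. We apply this idea to $\mathbf C$, together with their device of truncating the gradient dependence and removing the truncation afterwards.

At $\mathbf C$ the linear solutions are $r^{-2}h$, where $h$ solves the radial heat equation in $\mathbb R^3$. Unlike those of [FL], they are unbounded at the singular point. The value $h(0,t)$ selects a smooth minimal hypersurface near $\mathbf C$, and the flow is singular when that value is zero.

We therefore replace the exponential time factor of a Bessel mode by a Gevrey function of our choice. This is Tychonoff's series, as used in control theory [J, MRR]. The barriers leave a small error, which we remove on the next time interval, in an iteration reminiscent of [LR]. Boundary control of blow-up has also been studied for harmonic map flow [X].

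For Theorem 2 we absorb the control into the metric through a transport equation, as in [Si, Ts]. The new point is to translate the flow first, so that a static metric can encode a time-dependent control.

## 2. Preliminaries

Throughout, $C$ and $c$ are positive absolute constants, and $A\asymp B$ means $cB\le A\le CB$. The hypersurfaces $|\xi|=u(r,t)$ move by mean curvature exactly when
$$u_t=F[u]:=\frac{u_{rr}}{1+u_r^2}+\frac3ru_r-\frac3u.\tag{2}$$
In that case $|H|\le|u_t|$.

### The minimal leaves

There is a smooth, even, positive solution $W$ of $F[W]=0$ on $\mathbb R$, unique up to scaling [BDG, V, ADS]. For $z>0$ put $p=W'(z)$ and $q=z/W(z)$.

**Lemma 4.** *We have $q^2<p<q<1$. After a rescaling of $W$, as $z\to\infty$,*
$$W=z+z^{-2}+O(z^{-3}),\quad W'=1-2z^{-3}+O(z^{-4}),\quad W''=6z^{-4}+O(z^{-5}),\quad W'''=O(z^{-5}).$$

*Proof.* With a dot denoting $z\,d/dz$,
$$\dot q=q(1-pq),\qquad \dot p=3(1+p^2)(q-p).$$
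As $z\to0$ we have $q\to0$ and $p/q\to3/4$, so the inequalities hold for small $z$. For $0<q<1$,
$$\dot p-\dot q=-q(1-q^2)<0\ \text{ on } p=q,\qquad \dot p-2q\dot q=q(1-q)^3(3q^2+4q+3)>0\ \text{ on } p=q^2.$$
Hence the inequalities persist, and $(q,p)$ tends to the equilibrium $(1,1)$.

This equilibrium is a nonresonant node with eigenvalues $-3,-4$ and eigenvectors $(1,2),(1,3)$. Therefore
$$(1-q,1-p)=c_1z^{-3}(1,2)+c_2z^{-4}(1,3)+O(z^{-6}),\qquad(c_1,c_2)\neq(0,0).$$
Since $0<1-p<2(1-q)$, we must have $c_1>0$. Rescale so that $c_1=1$. The expansions follow from $W=z/q$, $W'=p$ and the system. ∎

For $y>0$ define
$$\lambda=y^{1/3},\qquad\rho=r+\lambda,\qquad U(r,y)=\lambda W(r/\lambda),\qquad J=\partial_yU.$$
Then $J=\frac13\lambda^{-2}Z(r/\lambda)$, where $Z=W-zW'=W(1-pq)>0$. Lemma 4 gives $Z=3z^{-2}+O(z^{-3})$ and $2+zZ'/Z=O((1+z)^{-1})$. Since $J_y/J=-(2+zZ'/Z)/(3y)$, we obtain
$$\begin{gathered}
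U\asymp\rho,\quad 0\le U_r<1,\quad |U-r|+\rho^2|U_{rr}|\le Cy\rho^{-2},\quad U-rU_r=3yJ,\\
J\asymp\rho^{-2},\qquad \rho|J_r|+\rho^2|J_{rr}|\le CJ,\qquad |J_y|\le C\frac{\lambda}{\rho y}J,\\
U(1,y)=1+y+O(y^{4/3}),\qquad J(1,y)=1+O(y^{1/3})\qquad(y\to0).
\end{gathered}\tag{3}$$

### The linearization

For a profile $v$ with $S=v-rv_r>0$, put
$$\beta[v]=3-\frac{2rv_{rr}}{1+v_r^2}\Big(\frac{v_r}{1+v_r^2}+\frac rS\Big),\qquad \mathcal A_vw=\frac{w_{rr}}{1+v_r^2}+\frac{\beta[v]}r\,w_r.$$
Let $F'[v]$ be the linearization of $F$ at $v$. Since $S_r=-rv_{rr}$, the product rule gives
$$F'[v](Sw)=w\,F'[v]S+S\,\mathcal A_vw.\tag{4}$$
As $F'[U]J=0$, it follows that $F'[U](Jw)=J\mathcal A_Uw$.

Let $\mathcal L=\frac12\partial_r^2+\frac1r\partial_r$, which is half the radial Laplacian of $\mathbb R^3$. Write $[\phi]=|\phi|+\rho|\phi_r|+\rho^2|\phi_{rr}|$.

**Lemma 5.** *For $U=U(\cdot,y)$,*
$$\beta[U]\ge\tfrac{11}{12},\qquad |(\mathcal A_U-\mathcal L)w|\le C\frac\lambda\rho\Big(|w_{rr}|+\frac{|w_r|}r\Big).$$
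*If $[\phi]\le c\rho$, then $|F[U+\phi]-F'[U]\phi|\le C[\phi]^2\rho^{-3}$.*

*Proof.* The system for $(q,p)$ gives
$$\beta[U]=3-6(q-p)\frac p{1+p^2}-6q\,\frac{q-p}{1-pq}.$$
The last fraction decreases in $p$, so it is at most its value $q/(1+q+q^2)\le\frac13$ at $p=q^2$. Hence
$$\beta[U]\ge3-3q(1-q)-2q\ge\tfrac{11}{12}.$$
By Lemma 4, both $\beta[U]-1$ and $(1+U_r^2)^{-1}-\frac12$ are $O(\lambda/\rho)$. Finally, Taylor's formula bounds the nonlinear remainder by $C(|\phi_r\phi_{rr}|+|U_{rr}|\phi_r^2+\phi^2\rho^{-3})$. ∎

### The truncated equation

Fix a smooth, even, positive function $\kappa$ that equals $(1+p^2)^{-1}$ for $|p|\le2$ and is constant for $|p|\ge3$. We first solve
$$u_t=\kappa(u_r)u_{rr}+\frac3ru_r-\frac3u.\tag{5}$$
On the unit ball $B_1\subset\mathbb R^4$, this is the radial form of
$$u_t=a_{ij}(Du)D_{ij}u-3/u,\qquad a_{ij}(P)=\delta_{ij}-(1-\kappa(|P|))\frac{P_iP_j}{|P|^2}.$$
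The coefficients are smooth, uniformly elliptic, and homogeneous of degree zero for large $P$. We use two standard facts about such equations; see [LSU, Chs. IV, VI] or [Lie, Chs. XI, XII].

**(P1)** A smooth positive radial solution on $\overline B_1\times(-\infty,t_1]$ continues smoothly and radially, with any smooth continuation of its boundary value, as long as it stays bounded away from zero.

**(P2)** Let $Q_\ell=B_\ell(x_*)\times(t_*-\ell^2,t_*]$. If a solution satisfies $u\ge c\ell$ and $\operatorname{osc}u\le C\ell$ on $Q_\ell$, then $|D^k\partial_t^mu|\le C_{k,m}\ell^{1-k-2m}$ on $Q_{\ell/2}$ for $k+m\ge1$. By the linear Schauder estimates, the difference $\phi$ of two such solutions therefore satisfies
$$\big(\ell|D\phi|+\ell^2|D^2\phi|+\ell^2|\phi_t|\big)(x_*,t_*)\le C\sup_{Q_\ell}|\phi|.$$

## 3. Moving from one leaf to another

In this section $a>0$ is smaller than an absolute constant, and
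$$L=|\log a|,\qquad\tau=L^{-2/5},\qquad|\log(b/a)|\le6L^{4/5}.\tag{6}$$
We write $A\lesssim B$ for $A\le e^{CL^{4/5}}B$, and $A\approx B$ if also $B\lesssim A$. The factor $e^{CL^{4/5}}$ is $a^{-o(1)}$, so any fixed positive power of $a$ absorbs it.

Fix a Gevrey function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac13]$, $\chi=0$ on $[\frac23,\infty)$, and $|\chi^{(k)}|\le C^{k+1}(k!)^{3/2}$. Put
$$y(t)=\chi(t/\tau)\,a+(1-\chi(t/\tau))\,b.$$
Then $y\approx a$ and $|y'|\lesssim a$.

**Lemma 6.** *Let $f_0\in C_c^\infty(\mathbb R^3)$ be radial, with $|f_0|\le a^{6/5}$ and $|D^2f_0|\le Ca$. There is a smooth radial solution of $h_t=\mathcal Lh$ on $\mathbb R^3\times[0,\tau]$ such that $h(\cdot,0)=a+f_0$, $h\equiv b$ for $t\ge2\tau/3$, and*
$$|h(0,t)-y(t)|\le a^{6/5},\qquad |h_{rr}|+|h_r|/r\lesssim a\quad(r\le1).$$

*Proof.* Let $v=e^{t\mathcal L}f_0$. For $t>0$ define
$$\eta(t)=y(t)+\chi(t/\tau)\,v(0,t),\qquad h(r,t)=\sum_{k\ge0}\eta^{(k)}(t)\frac{2^kr^{2k}}{(2k+1)!}.$$
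For $t\le\tau/3$ this is the Taylor series of the entire function $a+v(\cdot,t)$. On that interval the claims follow from the maximum principle for $v$ and $D^2v$.

By the heat kernel formula, $v(0,t)$ is holomorphic in $\operatorname{Re}t>0$ and bounded by $(|t|/\operatorname{Re}t)^{3/2}\sup|f_0|$. Cauchy's estimates and the Leibniz rule give
$$|\eta^{(k)}(t)|\le(a+b)(C/\tau)^{k+1}(k!)^{3/2}\qquad(t\ge\tau/4).$$
We have $(2k+1)!\ge(k!)^2$ and, by Cauchy–Schwarz, $\sum_kB^k/\sqrt{k!}\le\sqrt2\,e^{B^2}$. So the series converges locally uniformly with all derivatives, and termwise differentiation gives $h_t=\mathcal Lh$. For $r\le1$ we get $|h_{rr}|+|h_r|/r\le(a+b)e^{C/\tau^2}\lesssim a$. The other claims are immediate from the definition of $\eta$. ∎

Call a smooth profile $u$ on $[0,1]$ **$a$-prepared** if $f=(u-U(\cdot,a))/J(\cdot,a)$ satisfies, with $s=a^{1/10}$,
$$|f|\le a^{6/5}\ \text{ on }[0,1],\qquad s|f'|+s^2|f''|\le a^{6/5}\ \text{ on }[s,1-s].$$
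This definition contains no unspecified constant, so constants will not accumulate when we iterate.

**Proposition 7.** *Assume (6). Let $u$ be a smooth positive solution of (5) for $t\le0$ that is $a$-prepared at $t=0$. Then $u$ continues smoothly to time $\tau$, where it is $b$-prepared. For $0\le t\le\tau$, with $\rho=r+y(t)^{1/3}$,*
$$|u(r,t)-U(r,y(t))|\lesssim a\,(r^2+a^{1/5})\,\rho^{-2}.\tag{7}$$

*Proof.* **Step 1: the barriers.** Choose a cutoff $0\le\zeta\le1$ supported in $[s,1-s]$ and equal to $1$ on $[2s,1-2s]$. Choose a second cutoff $0\le\omega\le1$ equal to $1-\zeta$ on $[0,1]$ and to $0$ for $r\ge1+s$. We may assume that their $k$-th derivatives are $O(s^{-k})$ for $k\le2$.

Since $a^{6/5}s^{-2}=a$, Lemma 6 applies to $f_0=\zeta f$ and produces $h$. Put $G=a^{6/5}e^{t\mathcal L}\omega$. As $\int_{\mathbb R^3}\omega\le Cs$,
$$0\le G\le a^{6/5},\qquad|D^2G|\le Ca,\qquad G\le Ca^{13/10}t^{-3/2}.\tag{8}$$
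With $\sigma=a^{5/4}$, define
$$h^\pm=h\pm G\pm\sigma(2-r),\qquad y^\pm(t)=h^\pm(0,t),\qquad w^\pm=h^\pm-y^\pm,$$
$$u^\pm=U(r,y^\pm)+J(r,y^\pm)\,w^\pm.$$
We have $|y^\pm-y|\le3a^{6/5}$. Thus $y^\pm\asymp y$, and the corresponding values of $\rho$ and $J$ are comparable. Write $w^\pm=k^\pm\mp\sigma r$. Lemma 6 and (8) give
$$\frac{|k^\pm|}{r^2}+\frac{|k^\pm_r|}r+|k^\pm_{rr}|+|(y^\pm)'|\lesssim a,\qquad h_t^\pm=\mathcal Lk^\pm.\tag{9}$$
Since $\rho\gtrsim a^{1/3}$, it follows from (3) that
$$[Jw^\pm]\lesssim a+\sigma/\rho\lesssim a^{11/12},$$
which is much smaller than $\rho$. In particular $u^\pm\asymp\rho$ and $|u^\pm_r|\le2$, so the truncation does not affect $u^\pm$.

**Step 2: the differential inequalities.** Evaluate $U$ and $J$ at $y^\pm$, and let $\mathcal N=F[u^\pm]-F'[U](Jw^\pm)$. For $0<r\le1$, (4) and (9) give
$$\frac{u^\pm_t-F[u^\pm]}J=\pm\frac{\sigma\beta[U]}r+(\mathcal L-\mathcal A_U)k^\pm+\frac{J_y}J(y^\pm)'w^\pm-\frac{\mathcal N}J.$$
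By (3), (9) and Lemma 5, the second and third terms on the right have size $\lesssim a^{4/3}/\rho$, and the fourth has size $\lesssim a^{11/6}/\rho$. The first has size at least $\frac{11}{12}a^{5/4}/\rho$, so it dominates. Hence $u^+$ is a strict supersolution and $u^-$ a strict subsolution for $r>0$.

**Step 3: initial and boundary values.** The derivative of $U(r,\bar y)+J(r,\bar y)(h^\pm-\bar y)$ with respect to $\bar y$ is $J_y(r,\bar y)(h^\pm-\bar y)$. Therefore, whenever $\bar y\approx a$ and $|y^\pm-\bar y|+|h^\pm-\bar y|\le Ca^{6/5}$,
$$\Big|\frac{u^\pm-U(r,\bar y)}{J(r,\bar y)}-(h^\pm-\bar y)\Big|\lesssim a^{7/5}.\tag{10}$$
At $t=0$ we have $\pm(h^\pm-a-f)\ge\sigma$ on $[0,1]$. So (10) with $\bar y=a$ gives $u^-<u<u^+$ at that time.

At $r=1$, (3) gives $|u^\pm-1-h^\pm|\lesssim a^{4/3}$, while $h^+-h^-\ge2\sigma$. Hence $u^-(1,t)<u^+(1,t)$ on $[0,\tau]$. Continue $u(1,t)$ smoothly and strictly between these two values, and solve (5) using (P1).

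**Step 4: comparison.** Suppose that $u$ touches $u^+$ or $u^-$ for a first time. The contact cannot be at $r=1$, by the choice of boundary value. It cannot be at $0<r<1$, by Step 2. At $r=0$ we have $u_r=0$ and $u_r^\pm(0+,t)=\mp\sigma J$. The nonnegative function $\pm(u^\pm-u)$ would thus vanish at $r=0$ with negative right derivative, which is impossible.

So $u^-<u<u^+$, and by (P1) the solution exists up to time $\tau$. Estimate (7) follows from (3), (9) and $|y^\pm-y|\le3a^{6/5}$.

**Step 5: the final profile.** For $t\ge2\tau/3$ we have $h=b$, and $G\le\sigma$ by (8). Then (10) with $\bar y=b$ gives
$$|u-U(r,b)|\le4\sigma J(r,b).$$
Let $\tilde s=b^{1/10}$ and $\tilde s\le|x_*|\le1-\tilde s$. Apply (P2) to $u$ and $U(\cdot,b)$ at $(x_*,\tau)$ with $\ell=\tilde s/2$. This is allowed because $\ell^2\le\tau/3$ and $\sigma J\le C\sigma\ell^{-2}\ll\ell$ on the cylinder. Together with (3), it shows that $\tilde f=(u(\cdot,\tau)-U(\cdot,b))/J(\cdot,b)$ satisfies
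$$\tilde s|\tilde f'|+\tilde s^2|\tilde f''|\le C\sigma\quad\text{on }[\tilde s,1-\tilde s].$$
Since $C\sigma\le b^{6/5}$, the profile is $b$-prepared. ∎

## 4. Smooth flows with a prescribed neck size

From now on, $\lesssim$ at time $t$ refers to factors $\exp(Cd(t)^{-4})$. This is the previous convention with $a=\alpha(t)$. The constant $d_0$ is small and absolute.

**Proposition 8.** *Let $d:\mathbb R\to(0,d_0]$ be 1-Lipschitz, bounded away from zero, and constant on some interval $(-\infty,t_0]$. There is a smooth positive solution of (2) on $\{r\le\frac34\}\times\mathbb R$ such that*
$$|u_r|\le2,\quad u\ge cr,\quad u\gtrsim\alpha^{1/3},\quad u(0,t)\approx\alpha^{1/3},\quad|u_{rr}|\lesssim\alpha^{-1/3},\quad|u-r|\le\alpha^{1/4},\quad|u_t|\le\alpha^{1/4}.$$
*All constants are independent of $d$.*

*Proof.* **Step 1: iteration.** For $t\le t_0$ let $u=U(\cdot,\alpha(t_0))$. Put $t_{j+1}=t_j+d(t_j)^2$, so that $t_j\to\infty$. The Lipschitz bound on $d$ gives
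$$|\log\alpha(t)-\log\alpha(t_*)|\le6\,d(t_*)^{-6}|t-t_*|\quad\text{if }|t-t_*|\le d(t_*)^2.\tag{11}$$
Thus (6) holds with $a=\alpha(t_j)$, $b=\alpha(t_{j+1})$ and $\tau=t_{j+1}-t_j$. Applying Proposition 7 successively yields a smooth solution of (5) on $\overline B_1\times\mathbb R$ and a smooth function $y(t)$ with
$$y\approx\alpha,\qquad|y'|\lesssim\alpha,\qquad|u-U(r,y(t))|\lesssim\alpha\,(r^2+s^2)\rho^{-2},\qquad s:=\alpha^{1/10}.\tag{12}$$

**Step 2: derivative estimates.** Fix $(x_*,t_*)$ with $r_*=|x_*|\le\frac34$, and evaluate $\alpha,s,y,\rho$ there. Put $\phi=u-U(\cdot,y(t_*))$ and $\ell=\frac14\min\{\rho,s\}$. By (3), (11) and (12),
$$\sup_{Q_\ell}|\phi|\lesssim\alpha\,(r_*^2+s^2)\rho^{-2}.$$
This is much smaller than $\ell$; when $r_*\le s$, use $\ell\asymp\rho$ and $\rho^3\ge y$. So (P2) gives, at $(x_*,t_*)$,
$$\begin{aligned}
[\phi]+\rho^2|u_t|&\lesssim\alpha^{1/5}\,y\rho^{-2}&&\text{if }r_*\le s,\\
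|\phi|+s|\phi_r|+s^2|\phi_{rr}|+s^2|u_t|&\lesssim\alpha&&\text{if }s\le r_*\le\tfrac34.
\end{aligned}\tag{13}$$
Together with (3), this proves every asserted estimate except the bound on $u_t$ for $r\le s$. In particular $|u_r|\le2$, so $u$ solves (2) for $r\le\frac34$.

**Step 3: the mean curvature.** Work in the region $r\le s(t)$. By (3) and (13),
$$S:=u-ru_r\asymp y\rho^{-2}.$$
Moreover, $u_r$, $ru_{rr}$ and $r^2u_{rr}/S$ differ by $\lesssim\alpha^{1/5}$ from the corresponding bounded quantities for $U$. Lemma 5 therefore gives $\beta[u]>0$.

Equation (2) is invariant under time translation and parabolic scaling, so both $u_t$ and $S-2tu_t$ solve its linearization. Hence $(\partial_t-F'[u])S=2u_t$. By (4), the ratio $\Theta=u_t/S$ satisfies
$$\Theta_t=\mathcal A_u\Theta-2\Theta^2.$$
At $r=0$, the term $\Theta_r/r$ is read as $\Theta_{rr}$. We claim that
$$|\Theta|<m:=2\alpha^{-1/20}-\alpha^{-1/4}r^2\qquad\text{for }r\le s(t).$$
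This holds for $t\le t_0$, where $\Theta=0$. It holds at $r=s$, where $m=\alpha^{-1/20}$ and $|\Theta|\lesssim1$ by (13).

At a first interior contact $\pm\Theta=m$, we have $\pm\Theta_{rr}\le-2\alpha^{-1/4}$ and $\pm\Theta_r/r\le0$. Consequently
$$\pm\Theta_t\le-\tfrac25\alpha^{-1/4}+8\alpha^{-1/10}.$$
On the other hand, comparing with earlier times at the same $r$ and using (11) gives $\pm\Theta_t\ge-Cd^{-6}\alpha^{-1/20}$. These inequalities are incompatible when $d_0$ is small, which proves the claim.

It follows that $|u_t|\le2\alpha^{-1/20}S\lesssim\alpha^{17/60}$, and hence $|u_t|\le\alpha^{1/4}$. ∎

## 5. Proof of Theorem 1

Apply Proposition 8 to
$$d_n(t)=\max\{d(\max\{t,-n\}),\,d_0/n\}.$$
These functions converge locally uniformly to $d$. The resulting solutions $u_n$ are uniformly bounded and uniformly Lipschitz in $(x,t)$, so a subsequence converges locally uniformly to some $u$.

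On compact sets disjoint from $\{0\}\times K$, the $u_n$ have a common positive lower bound. By (P2), the convergence is smooth there for $r<\frac34$. This proves part 1.

The estimates of Proposition 8 pass to the limit. The principal curvatures are, up to sign,
$$\frac{u_{rr}}{(1+u_r^2)^{3/2}},\qquad\frac{u_r}{r\sqrt{1+u_r^2}},\qquad\frac1{u\sqrt{1+u_r^2}}.$$
Hence $\max|A|\approx\alpha^{-1/3}$, and part 3 follows.

If $t_*\in K$, then $u(r,t_*)=r$ and
$$|u(r,t)-r|\le\exp\big(-\tfrac14|t-t_*|^{-5}\big).\tag{14}$$
The parabolic rescalings at $(0,t_*)$ therefore converge to $\mathbf C$ as uniformly Lipschitz profiles. By (P2) they converge smoothly away from the vertex. This proves part 2. Since $\mathbf C$ has density greater than one, the flow is unit-regular.

Finally, (1) holds for each smooth flow $u_n$. Write its integrals over $B^4_{1/2}\times S^3$, with area element $u_n^3\sqrt{1+(u_n)_r^2}$. The integrands are uniformly bounded and converge wherever $x\ne0$. Dominated convergence proves part 4. ∎

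## 6. Closed hypersurfaces

**Proposition 9.** *Let $M_t$ be a flow from Theorem 1 with $d(0)=0$. There are $\varepsilon>0$, a smooth metric $g$ on $\mathbb R^8\times S^1$, and compact embedded hypersurfaces $\widetilde M_t\subset\mathbb R^8$ without boundary, such that:*

* *$\widetilde M_t=M_t$ in $B_{1/4}$, and $\widetilde M_t$ is smooth outside the origin;*
* *$g=|dX|^2+e^{-2x_1}d\theta^2$ on $B_{1/6}\times S^1$;*
* *for $|t|<\varepsilon$, $N_t=(\widetilde M_t+te_1)\times S^1$ moves by mean curvature for $g$ at all its regular points.*

*Proof.* **Step 1: closing up.** Choose a smooth function $P$ on $[0,\infty)$ that equals $z^2$ for $z\le\frac12$, is positive on $(0,1)$ and negative on $(1,\infty)$, and has $P'(1)<0$. Put
$$\widetilde M_0=\{|x|^2=P(|\xi|)\}.$$
Define $\widetilde M_t$ by replacing the conical part $|\xi|\le\frac12$ with the profile $r+\vartheta(r)(u(r,t)-r)$. Here $\vartheta$ is a cutoff equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac13$.

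Let $\Sigma=\widetilde M_0\setminus\{0\}$, and let $\widetilde D(X,t)$ be the signed distance to $\widetilde M_t$, positive outside. It is smooth near $\Sigma\times\{0\}$ and even in $x_1$. By (14), all its time derivatives vanish at $t=0$.

Put $\Sigma_t=\widetilde M_t+te_1$ and $D(X,t)=\widetilde D(X-te_1,t)$. On $\Sigma_t=\{D=0\}$, the unit normal, normal velocity and mean curvature are
$$\nu=\nabla D,\qquad V=-D_t,\qquad H=-\Delta D.$$
Define
$$E=V-H-\nu_1=(\Delta\widetilde D-\widetilde D_t)(X-te_1,t).$$
Then $E=0$ on $\Sigma_t\cap B_{1/4}(te_1)$, because $M_t$ moves by mean curvature.

On $\Sigma$ at $t=0$ we have $V=\nu_1=2x_1/|\nabla(|x|^2-P(|\xi|))|$. This vanishes exactly on $\Gamma=\Sigma\cap\{x_1=0\}$. On $\Gamma\times\{0\}$,
$$V_t=-\partial_1\nu_1\ne0,\qquad E_t=0,\qquad\nu\cdot\nu_t=0.\tag{15}$$
The second identity uses evenness in $x_1$ and the vanishing of the time derivatives of $\widetilde D$.

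**Step 2: eliminating time.** We use the Malgrange–Mather division theorem [GG, Ch. IV]. It states that if $D(X_0,\cdot)$ vanishes to order exactly $k$ at $t=0$, then every smooth function near $(X_0,0)$ equals $\sum_{j<k}f_j(X)t^j$ plus a smooth multiple of $D$, with smooth $f_j$.

For $X_0\in\Sigma\setminus\Gamma$ we have $k=1$. For $X_0\in\Gamma$ we have $k=2$. In the latter case, dividing $V$ itself and using $V_t\ne0$ shows that $t$ may be replaced by $V$ in the remainder. Thus every smooth $f$ can locally be written as
$$f=f_0(X)+f_1(X)V\quad\text{on }\{D=0\}.$$
Here $f_1=0$ if $X_0\notin\Gamma$, and $f_1(X_0)=(f_t/V_t)(X_0,0)$ if $X_0\in\Gamma$.

Apply this to $E$ and to the components of $\nu$:
$$\nu=Y_0(X)+VY_1(X),\qquad E=E_0(X)+VE_1(X)\qquad\text{on }\Sigma_t.\tag{16}$$
Let $\delta>0$ be small. By (15), we can shrink each neighbourhood so that
$$|Y_1\cdot\nu|\le\delta,\qquad|E_1|\le\delta\qquad\text{on }\Sigma\text{ at }t=0.\tag{17}$$
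If $|X_0|<\frac14$, we take $E_0=E_1=0$. If $|X_0|\ge\frac14$, we take the neighbourhood disjoint from $B_{1/5}$.

A partition of unity in $X$ preserves (16) and (17). So both hold near the compact set $\Sigma'=\Sigma\cap\{|X|\ge\frac1{10}\}$, for small $|t|$, and $E_0=E_1=0$ in $B_{1/5}$.

**Step 3: a transport equation.** On $\Sigma'$ we have $|V|\le1$, hence $Y_0\cdot\nu\ge1-\delta$. We can therefore solve the noncharacteristic problem
$$Y_0\cdot\nabla\varphi=E_0,\qquad\varphi|_\Sigma=0$$
in a thin neighbourhood $O$ of $\Sigma'$. Put $\mu=Y_1\cdot\nabla\varphi-E_1$. By (16),
$$\nu\cdot\nabla\varphi=E+\mu V\qquad\text{on }\Sigma_t\cap O.$$
On $\Sigma'$ we have $\nabla\varphi=E_0\nu/(Y_0\cdot\nu)$ and $|E_0|\le\sup_{\Sigma'}|E(\cdot,0)|+\delta$. By (17), $|\mu|<\frac12$ on $O$ if $\delta$ is small and $O$ is thin enough. We may also assume $\varphi=\mu=0$ on $O\cap B_{1/6}$.

Multiply $\varphi$ and $\mu$ by a cutoff that is compactly supported in $O$ and equals $1$ near $\Sigma'$. Set $\psi=x_1+\varphi$. For small $|t|$ we obtain
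$$(1+\mu)V=H+\nu\cdot\nabla\psi\tag{18}$$
at every regular point of $\Sigma_t$. Near $\Sigma'$ this is the identity above. In $B_{1/6}$ it says that $E=0$.

**Step 4: the metric.** Define
$$g=(1+\mu)\,|dX|^2+(1+\mu)^{-7}e^{-2\psi}\,d\theta^2.$$
For any hypersurface $M\subset\mathbb R^8$, the $g$-area of $M\times S^1$ is $2\pi\int_Me^{-\psi}$. Normal lengths are multiplied by $(1+\mu)^{1/2}$. By the first variation formula, the mean curvature and normal velocity of $\Sigma_t\times S^1$ are
$$H_g=(1+\mu)^{-1/2}(H+\nu\cdot\nabla\psi),\qquad V_g=(1+\mu)^{1/2}V.$$
They are equal by (18). ∎

**Proof of Theorem 2.** Apply Theorem 1 and Proposition 9 to the closed set
$$\{0\}\cup\bigcup_{j\ge1}4^{-j}(1+K).$$
Choose $j$ with $2\cdot4^{-j}<\min\{\varepsilon,\frac1{12}\}$, and restrict to the time interval $[4^{-j},2\cdot4^{-j}]$. The singular times there are exactly $4^{-j}(1+K)$.

Near its singular circles, $N_t$ is the limit of the smooth $g$-flows $(M_t^n+te_1)\times S^1$, where $M^n_t$ has profile $u_n$. Their mean curvatures are uniformly bounded. Hence $N_t$ has bounded mean curvature, and (1) follows as in Section 5. A time translation and a constant rescaling of $g$ turn the time interval into $[0,1]$ and the singular times into $K$.

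In dimension $9+k$, take the product with a flat torus $T^k$. The flow lies in $B^8_R\times T^{k+1}$ for some $R$. This domain embeds smoothly in $\mathbb R^{9+k}$, and hence in any manifold of that dimension. Extend the metric arbitrarily outside a neighbourhood of the flow. ∎

**Proof of Corollary 3.** Choose a continuous function $e:\mathbb R\to[0,d_0]$ that vanishes exactly at $0$ and satisfies $\exp(\frac14e(t)^{-5})\ge R(t)$ on $[-1,0)$. Put $d(t)=\inf_{t'}(e(t')+|t-t'|)$. Then $d$ is 1-Lipschitz, $d\le e$, and $d$ vanishes exactly at $0$.

Since $d_0$ is small, Theorem 1 gives $\max|A|\ge\exp(\frac14d^{-5})\ge R$ on $[-1,0)$. By Section 5, this lower bound holds at the points with $x=0$. For small $|t|$ their translates lie in $B_{1/6}$, where the slices $\theta=\text{const}$ of $g$ are flat and totally geodesic. So the closed flow of Proposition 9 satisfies the same lower bound. ∎

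## References

[AAG] S. Altschuler, S. Angenent, Y. Giga, *Mean curvature flow through singularities for surfaces of rotation*, J. Geom. Anal. 5 (1995).

[ADS] S. Angenent, P. Daskalopoulos, N. Sesum, *Type II smoothing in mean curvature flow*, arXiv:2108.08725.

[BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[Ch] J. Chen, *Prescribing finite first singular sets of mean curvature flow in $\mathbb R^3$*, arXiv:2611.29429.

[CM] T. H. Colding, W. P. Minicozzi II, *The singular set of mean curvature flow with generic singularities*, Invent. Math. 204 (2016).

[DHS] J. M. Daniels-Holgate, O. Hershkovits, G. Székelyhidi, *Generic mean curvature flow has finitely many singularities*, arXiv:2610.12763.

[FL] M. Fila, J. Lankeit, *Lack of smoothing for bounded solutions of a semilinear parabolic equation*, Adv. Nonlinear Anal. 9 (2020).

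[GG] M. Golubitsky, V. Guillemin, *Stable Mappings and Their Singularities*, Springer, 1973.

[HZ] Y. Huang, X. Zhao, *On the rate of convergence of cylindrical singularity in mean curvature flow*, arXiv:2510.23499.

[J] B. F. Jones, Jr., *A fundamental solution for the heat equation which is supported in a strip*, J. Math. Anal. Appl. 60 (1977).

[Lie] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[Liu] Z. Liu, arXiv:2110.13137; and *On Simon's area-minimizing hypersurfaces with fractal singular sets*, arXiv:2609.31615.

[LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995).

[LSU] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

[Mi] T. Miura, *An example of a mean-convex mean curvature flow developing infinitely many singular epochs*, arXiv:1411.6249.

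[MRR] P. Martin, L. Rosier, P. Rouchon, *Null controllability of the heat equation using flatness*, Automatica 50 (2014).

[Si] L. Simon, *Stable minimal hypersurfaces in $\mathbb R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\mathbb R^\ell$*, Ann. of Math. 197 (2023).

[SS] M. Stolarski, W.-B. Su, *Existence of Lagrangian mean curvature flow singularities with bounded mean curvature*, arXiv:2611.06248.

[St1] M. Stolarski, *Existence of mean curvature flow singularities with bounded mean curvature*, Duke Math. J. 172 (2023).

[St2] M. Stolarski, *On the structure of singularities of weak mean curvature flows with mean curvature bounds*, arXiv:2311.16262.

[Ts] R. Tsiamis, *Mean curvature flows with prescribed singular sets*, arXiv:2604.14139.

[V] J. J. L. Velázquez, *Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow*, Ann. Scuola Norm. Sup. Pisa 21 (1994).

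[X] S. Xiang, *Controlled harmonic map heat flow and blow-up from the disk to the sphere*, arXiv:2609.10129.
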